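\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\renewcommand{\L}{\mathscr{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Large solutions under the capacity density condition]
{Uniqueness of large solutions with monotone absorption under the capacity density condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

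\begin{abstract}
We prove that $\Delta u=f(u)$ has at most one solution blowing up at the boundary
whenever $f$ is continuous and nondecreasing and the bounded domain satisfies the
capacity density condition. No convexity or growth condition is placed on $f$, and the
boundary need not be a graph anywhere. The result covers snowflakes, complements of thick
Cantor sets, all simply connected planar domains and, more generally, all planar domains
in which Hardy's inequality holds. The main tool is an explicit positive super-solution
of the linearized equation. It is built from the torsion functions of the level sets of
the solution, and its bounds do not depend on the shape of the domain. We combine it with
a Phragm\'en--Lindel\"of type estimate and the Keller--Osserman bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge2$, be a bounded open set, let
$\delta(x):=\dist(x,\partial\Omega)$, and let $f:\R\to\R$ be continuous and
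nondecreasing. This paper is concerned with uniqueness for the nonlinear problem
\begin{equation}\tag{N}\label{N}
-\Delta u+f(u)=0\quad\text{in }\Omega,\qquad u(x)\to+\infty\quad\text{as }\delta(x)\to0,
\end{equation}
whose solutions are called \emph{large}. We approach it through the linear problem
\begin{equation}\tag{L}\label{L}
-\Delta h+f'(U)h=0,
\end{equation}
where $U$ is a solution of the same equation with large constant boundary values.

Existence for \eqref{N} is governed by the condition of Keller \cite{Keller} and
Osserman \cite{Osserman},
\begin{equation}\tag{KO}\label{KO}
f>0\text{ near }+\infty\quad\text{and}\quad\int^\infty\frac{ds}{\sqrt{F(s)}}<\infty,
\qquad F(s):=\int_0^sf .
\end{equation}
Uniqueness was proved for powers and related nonlinearities in smooth domains by Loewner
and Nirenberg \cite{LN} and by Bandle and Marcus \cite{BM}. Marcus and V\'eron
\cite{MV97,MV03} treated powers and convex $f$ when the boundary is locally a continuous
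graph. Bandle, Moroz and Reichel \cite{BMR} added a Hardy potential $\mu/\delta^2$ and
conjectured that the solution of fastest growth is still unique; for results in this
direction see Du and Wei \cite{DW} and Marcus \cite{Marcus}. The usual argument compares
two large solutions near the boundary and then uses that $(1+\eps)u$ is a super-solution.
This step is not available if $f$ is only monotone.

Whether monotonicity alone gives uniqueness in smooth domains was asked by Costin,
Dupaigne and Goubet \cite{CDG}. It does in a ball \cite{CD,CDG}. For other domains,
\cite{CDG} assumes nonnegative mean curvature and an asymptotic convexity condition.
L\'opez-G\'omez, Maire and V\'eron \cite{LMV} treat graph domains under conditions of
superadditivity type. Recently Kim \cite{Kim} obtained uniqueness in $C^{1,1}$ domains and
in convex domains under further structural hypotheses on $f$.

We consider sets whose boundary has neither a normal nor a direction along which
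solutions could be translated. The only requirement is the \emph{capacity density
condition}: there is $c_0>0$ such that
\begin{equation}\tag{CDC}\label{CDC}
\capa\big(\ol B_r(\xi)\setminus\Omega,\,B_{2r}(\xi)\big)\ge c_0r^{N-2}
\qquad\text{for all }\xi\in\partial\Omega,\ r>0 .
\end{equation}
Here $\capa(E,B)$ is the infimum of $\int|\nabla\varphi|^2$ over all
$\varphi\in C_c^\infty(B)$ with $\varphi\ge1$ on $E$. Our main result, Theorem
\ref{t-main}, says that under \eqref{CDC}
\begin{center}
\fbox{\eqref{N} has at most one solution, for every continuous nondecreasing $f$.}
\end{center}
Condition \eqref{CDC} holds for all domains with exterior corkscrews, such as NTA domains
and the von Koch snowflake. It holds if $\partial\Omega$ is Ahlfors regular of dimension
greater than $N-2$, and for every bounded simply connected planar domain. By a theorem of
Ancona \cite{Ancona} it implies Hardy's inequality, and for $N=2$ it is equivalent to it.
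For a power, uniqueness under \eqref{CDC} already follows from two-sided bounds and a
convexity argument of Marcus and V\'eron \cite{MV98}; see also \cite{DKS}. The difficulty
is to do without convexity and without translations at the same time.

The replacement for $(1+\eps)u$ is the following. Extend $U$ to a compactly supported
super-solution in $\R^N$, and let $\tau_t$ be the torsion function of the set $\{U>t\}$.
Then
\begin{equation}\label{e-intro}
h=\frac{N-2}{N}\,U+\int\tau_t\,df(t)\qquad\text{satisfies}\qquad
-\Delta h+f'(U)h\ge\frac2N\,f(U).
\end{equation}
This is our second main result; the precise statement is Theorem \ref{t-super}. It
requires no thickness of the complement. The uniqueness proof then has three steps.
\begin{itemize}
\item[(i)] By \eqref{e-intro}, multiplying $f$ or the boundary value by $1+\eps$ changes
the solution at an interior point by $O(\eps)$, however large the boundary value is. This
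settles the cases of very fast and of very slow growth of $f$.
\item[(ii)] Under \eqref{CDC}, the derivative of $U$ with respect to its boundary value
obeys a scale invariant bound on every level set of $U$.
\item[(iii)] For the remaining $f$ there are infinitely many levels at which this bound is
comparable with the effect of the source $\frac2Nf(U)$ in \eqref{e-intro}. The total
effect of the source is finite, and this forces the derivative to tend to zero.
\end{itemize}

Section \ref{s-lin} deals with the linear problem and contains the proof of
\eqref{e-intro}. In Section \ref{s-nonlin} we derive upper and lower bounds for the
nonlinear problem and carry out step (ii). The uniqueness theorem is proved in Section
\ref{s-main}. Section \ref{s-cons} gives two consequences, and Section \ref{s-open} lists
open problems.

\section{Linear problem}\label{s-lin}

\subsection{Definitions}
For $\rho\ge0$ put $D_\rho:=\{x\in\Omega:\delta(x)>\rho\}$. A \emph{sub-solution} is a
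continuous function with $\Delta v\ge f(v)$ in the sense of distributions.
\emph{Super-solutions} satisfy the reverse inequality, and the minimum of two of them is
again one. If $v$ is a sub-solution and $u$ is a super-solution in a bounded open set,
then $(v-u)_+$ is subharmonic. Hence $v\le u$ if $\limsup(v-u)\le0$ at the boundary. We
use this comparison principle freely.

\begin{definition}
A function $f\in C^\infty(\R)$ is \emph{admissible} if it is positive, nondecreasing and
satisfies \eqref{KO}.
\end{definition}

In Sections \ref{s-lin} and \ref{s-nonlin} the function $f$ is admissible. We set
$$
\psi(t):=\int_t^\infty\frac{ds}{\sqrt{2F(s)}}\quad(t\ge0),\qquad
\phi:=\psi^{-1}\quad\text{on }(0,\psi(0)] .
$$
Thus $\phi'=-\sqrt{2F(\phi)}$ and $\phi''=f(\phi)$.

Let $D$ be a bounded open set which is regular for the Dirichlet problem. For $\theta>0$
let $U=U_\theta\in C(\ol D)$ be the solution of
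\begin{equation}\label{e-U}
\Delta U=f(U)\quad\text{in }D,\qquad U=\theta\quad\text{on }\partial D .
\end{equation}
It is smooth in $D$ and $U\le\theta$. \emph{We always assume that $U\ge0$.} In Section
\ref{s-main} this will be ensured by a normalization of $f$. Put
$$
\L:=-\Delta+f'(U).
$$
Solutions of $\L h=0$ are called \emph{harmonics}, and continuous functions with
$\L h\ge0$ are called \emph{super-harmonics}. For $\alpha\ge0$ let $G_\alpha$ be the Green
operator of $\L+\alpha$ in $D$, and let $G:=G_0$. These operators map bounded functions to
functions in $C(\ol D)$ which vanish on $\partial D$.

By the implicit function theorem, applied to the integral form of \eqref{e-U}, $U_\theta$
is a $C^1$ function of $\theta$ with values in $C(\ol D)$. The function
\begin{equation}\label{e-w}
w:=\theta\,\partial_\theta U_\theta
\end{equation}
is the positive harmonic with boundary value $\theta$.

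\subsection{The torsion functions of the level sets}
Fix $\alpha\ge0$ and put
$$
\kappa:=\frac2N\quad\text{if }\alpha=0,\qquad\kappa:=0\quad\text{if }\alpha>0 .
$$
The $\alpha$-\emph{torsion function} of a bounded open set $E$ is the Green potential of
the constant $1$ for $-\Delta+\alpha$ in $E$, extended by zero. It increases with $E$. It
is at most $1/\alpha$, and it is at most $R^2$ if $E$ lies in a ball of radius $R$.

The next lemma is the heart of the paper. Its first step uses Weinberger's function
$|\nabla\tau|^2+\frac2N\tau$ from \cite{Weinberger}.

\begin{lemma}\label{l-torsion}
Let $g\in C^\infty(\R^N)$ have bounded second derivatives and finitely many critical
points. Assume that $0$ is a regular value, that $B:=\{g>0\}$ is a ball, and that
$\Delta g\le f(g)$ in $B$. For $t\ge0$ let $\tau_t$ be the $\alpha$-torsion function of
$E_t:=\{g>t\}$. If $x\in B$ and $g(x)$ is a regular value, then
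\begin{equation}\label{e-key}
|\nabla g(x)|\,|\nabla\tau_{g(x)}(x)|\le
(1-\kappa)g(x)+f(0)\tau_0(x)+\int_0^\infty\tau_t(x)f'(t)\,dt
+\max_{\partial B}|\nabla g||\nabla\tau_0| .
\end{equation}
Gradients of $\tau_t$ on $\partial E_t$ are taken from inside $E_t$.
\end{lemma}

\begin{proof}
Write $\tau(x,t)=\tau_t(x)$ and $q=|\nabla g|$. On an interval of regular values the sets
$E_t$ vary smoothly, so $\tau$ is smooth up to the graph $\{t=g(x)\}$. The function
$m:=-\partial_t\tau$ solves $(-\Delta+\alpha)m=0$ in $E_t$. Taking the gradient and the
Laplacian of the identity $\tau(x,g(x))=0$, and using $\Delta\tau=-1$ on $\partial E_t$,
we get
\begin{equation}\label{e-had}
\nabla\tau=m\nabla g,\qquad q^2\partial_tm+2\nabla m\cdot\nabla g=-1-m\Delta g
\qquad\text{on }\partial E_t .
\end{equation}
By Hopf's lemma $m>0$ on $\partial E_t$. Let $A(\cdot,t)$ be the solution of
$$
(-\Delta+\alpha)A=0\quad\text{in }E_t,\qquad
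A=q|\nabla\tau|=mq^2\quad\text{on }\partial E_t .
$$

\emph{Step 1.} We claim that for regular $t$
\begin{equation}\label{e-Xi}
\Xi:=mA-|\nabla\tau|^2-\kappa\tau\ge0\quad\text{in }E_t .
\end{equation}
Let $P:=(|\nabla\tau|^2+\kappa\tau)^{1/2}$. If $\alpha>0$, then
$(-\Delta+\alpha)\nabla\tau=0$ and hence $(-\Delta+\alpha)P\le0$. If $\alpha=0$, then the
matrix $Q:=D^2\tau+\frac1NI$ has trace zero, and
$$
\nabla P^2=2Q\nabla\tau,\qquad\Delta P^2=2|Q|^2,\qquad
P\Delta P=|Q|^2-\frac{|Q\nabla\tau|^2}{P^2}\ge0 .
$$
So in both cases $(-\Delta+\alpha)P\le0$. On the other hand
$(-\Delta+\alpha)\sqrt{mA}\ge0$, because $\sqrt{mA}$ is the geometric mean of two positive
solutions. The functions $P$ and $\sqrt{mA}$ agree on $\partial E_t$, and \eqref{e-Xi}
follows.

\emph{Step 2.} Let $x\in\partial E_t$ with $t$ regular. Then $\Xi(x,t)=0$, while
$\Xi(x,s)\ge0$ for $s$ slightly smaller than $t$. Therefore, by \eqref{e-had},
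\begin{align*}
0\ge\partial_t\Xi&=A\,\partial_tm+m\,\partial_tA+2\nabla\tau\cdot\nabla m+\kappa m\\
&=m\big(\partial_tA+q^2\partial_tm+2\nabla m\cdot\nabla g+\kappa\big)
=m\big(\partial_tA-1+\kappa-m\Delta g\big).
\end{align*}
This gives
\begin{equation}\label{e-At}
\partial_tA\le1-\kappa+f(t)\,m
\end{equation}
on $\partial E_t$. Since $\partial_tA-f(t)m$ is annihilated by $-\Delta+\alpha$ and
$1-\kappa\ge0$, inequality \eqref{e-At} holds in all of $E_t$.

\emph{Step 3.} Let $t_*>0$ be a critical value and $x\in E_{t_*}$. We show that
$\tau(x,\cdot)$ is continuous at $t_*$ and that $A(x,\cdot)$ has a two-sided limit there.

The boundary values of $A$ are bounded uniformly in $t$. Indeed, let $y\in\partial E_t$.
By Taylor's formula, $\{g\le t\}$ contains a ball of radius $r=q(y)/\|D^2g\|_\infty$ with
$y$ on its boundary. The usual barrier in an annulus gives
$|\nabla\tau_t(y)|\le C(r^{-1}\max\tau_0+r)$, and so $q|\nabla\tau_t|\le C$.

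Let $X$ be Brownian motion with generator $\Delta$, started at $x$, and let $\sigma_t$ be
its exit time from $E_t$. Then
$$
\tau(x,t)=\mathbb E\int_0^{\sigma_t}e^{-\alpha s}ds,\qquad
A(x,t)=\mathbb E\big[e^{-\alpha\sigma_t}(q|\nabla\tau_t|)(X_{\sigma_t})\big].
$$
Points are polar since $N\ge2$. Almost surely, therefore, $X$ leaves $E_{t_*}$ at a
noncritical point of $g$ and then enters $\{g<t_*\}$ immediately. Hence
$\sigma_t\to\sigma_{t_*}$ almost surely as $t\to t_*$, and $\tau_t\to\tau_{t_*}$ in
$E_{t_*}$. Near a noncritical point of $\partial E_{t_*}$ the boundary Schauder estimates
show that the gradients converge as well. Dominated convergence now gives the assertion on
$A$.

Finally, integrate \eqref{e-At} at the point $x$ over $0<t<g(x)$. By Step 3 the finitely
many critical values contribute nothing, and
$$
\int_0^{g(x)}f(t)\,m(x,t)\,dt=f(0)\tau_0(x)+\int_0^\infty\tau_t(x)f'(t)\,dt .
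$$
Since $A(x,0)\le\max_{\partial B}q|\nabla\tau_0|$, we obtain \eqref{e-key}.
\end{proof}

\subsection{Construction of super-harmonics}

\begin{theorem}\label{t-super}
{\sc(Universal super-harmonics)}
Let $U$ solve \eqref{e-U}, where $D\subset B_{R_0}(0)$, and put $R:=R_0+\psi(0)+1$.
\begin{itemize}
\item[(i)] There is $h_0\in C(D)$ such that
$$\L h_0\ge\tfrac2Nf(U),\qquad0\le h_0\le U+R^2f(U).$$
\item[(ii)] For every $\alpha>0$ there is $h_\alpha\in C(D)$ such that
$$(\L+\alpha)h_\alpha\ge0,\qquad U\le h_\alpha\le U+f(U)/\alpha .$$
\end{itemize}
\end{theorem}

\begin{proof}
Extend $U$ by $\theta$ to $\R^N$. The extension is a super-solution, being the uniform
limit of the super-solutions $\min\{U,\theta-\eps\}$. Extend $\phi$ by $+\infty$ to the
left of its domain and by $0$ to the right. Since $\phi'\le0$ and $\phi'(\psi(0))=0$, the
function $\phi(|x|-R_0)$ is a super-solution in $\{|x|>R_0\}$. Hence
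$$
g(x):=\min\{U(x),\phi(|x|-R_0)\}
$$
is a nonnegative super-solution in $\R^N$. It equals $U$ in $D$ and vanishes outside
$B_{R-1}(0)$. Let $\tau_t$ be the $\alpha$-torsion function of $\{g>t\}$ for $t>0$, let
$\tau_0$ be that of $B_R(0)$, and put
$$
Y:=f(0)\tau_0+\int_0^\infty\tau_tf'(t)\,dt,\qquad h_\alpha:=(1-\kappa)g+Y .
$$
Since $\tau_t(x)=0$ for $t>g(x)$, we have $0\le Y\le f(g)\max\tau_0$. This gives the
stated bounds on $h_\alpha$.

To prove the differential inequalities, let $\omega_\eps$ be a standard mollifier and
$$
g_\eps:=g*\omega_\eps+\eps(R^2-|x-\xi_\eps|^2).
$$
By Sard's theorem we can choose $\xi_\eps\to0$ so that all critical points of $g_\eps$ are
nondegenerate. For small $\eps$ we have $\{g_\eps>0\}=B_R(\xi_\eps)$, and in this ball
$\Delta g_\eps\le f(g_\eps)+\eta_\eps$ with constants $0<\eta_\eps\to0$. Define $Y_\eps$
as above, with $g_\eps$, $f+\eta_\eps$ and $B_R(\xi_\eps)$ in place of $g$, $f$ and
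$B_R(0)$.

The $\alpha$-torsion function $\tau$ of a smooth set $E$ satisfies
$\Delta\tau=\alpha\tau-\one_E+|\nabla\tau|\,dS|_{\partial E}$ in $\R^N$. The coarea
formula therefore gives
$$
\Delta Y_\eps=\alpha Y_\eps-f(g_\eps)-\eta_\eps+f'(g_\eps)k_\eps
\quad\text{in }B_R(\xi_\eps),
$$
where $k_\eps$ is the left hand side of \eqref{e-key} for $g_\eps$. By Lemma
\ref{l-torsion},
$$
0\le k_\eps\le(1-\kappa)g_\eps+Y_\eps+C\eps\quad\text{almost everywhere}.
$$
For $0<s<t$ and small $\eps$ we have
$\{g>t+s\}\subset\{g_\eps>t\}\subset\{g>t-s\}$. As $\tau_t(x)$ is monotone in $t$, it
follows that $Y_\eps\to Y$ pointwise and boundedly. The convergence is locally uniform in
$B_R(0)$ because $\Delta Y_\eps$ is bounded. So $Y$ is continuous in $D$ and
$$
\Delta Y\le\alpha Y-f(U)+f'(U)h_\alpha\quad\text{in }D .
$$
Together with $\Delta U=f(U)$ and $Y\le h_\alpha$ this yields
$(\L+\alpha)h_\alpha\ge\kappa f(U)$.
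\end{proof}

\begin{corollary}\label{c-stab}
Let $1\le\lambda\le2$, and let $U$, $\L$ and $G$ be formed with $f/\lambda$ in place of
$f$. Then
\begin{equation}\label{e-stab}
G\big(f(U)\big)+\theta\,\partial_\theta U+\lambda\,\partial_\lambda U
\le C\big(U+f(U)\big)\quad\text{in }D .
\end{equation}
The three terms on the left are nonnegative, and $C$ depends only on $N$ and on upper
bounds for $\operatorname{diam}D$ and $\psi(0)$.
\end{corollary}

\begin{proof}
Put $\Psi:=G(f(U)/\lambda)$. Theorem \ref{t-super}\,(i) for $f/\lambda$ and the maximum
principle give $\Psi\le\frac N2h_0$. Differentiating the equation we find
$\lambda\,\partial_\lambda U=\Psi$. Finally $\L(U+\Psi)=f'(U)U/\lambda\ge0$, and
$U+\Psi=\theta$ on $\partial D$. Hence $\theta\,\partial_\theta U\le U+\Psi$.
\end{proof}

\section{Estimates for the nonlinear problem}\label{s-nonlin}

From now on $\Omega$ satisfies \eqref{CDC}. In this section $c$, $C$ and $\beta$ are
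positive constants which depend only on $N$ and $c_0$. In particular they do not depend
on $f$. For $t>0$ we introduce the lengths
$$
\ell(t):=\sqrt{\frac t{f(t)}},\qquad T(t):=\sum_{k\ge0}\ell(2^kt)=\ell(t)+T(2t).
$$
Monotonicity of $f$ gives $\frac s2f(\frac s2)\le F(s)\le sf(s)$ and
\begin{equation}\label{e-ell}
\ell(s)\le\sqrt{s/t}\;\ell(t)\quad\text{for }s\ge t,\qquad
c\,T(2t)\le\psi(t)\le C\,T(t/2).
\end{equation}
Thus $T$ is finite and $T(t)\to0$ as $t\to\infty$.

\subsection{The role of the capacity density condition}
Condition \eqref{CDC} makes $\Omega$ regular for the Dirichlet problem. Apart from this,
it enters only through the following standard estimate.

\begin{lemma}\label{l-cdc}
Let $\rho\ge0$ and $b\ge0$. Let $z\in C(\ol{D_\rho})$ vanish on $\partial D_\rho$ and
satisfy $0\le z\le M$ and $-\Delta z\le b$. Then
$$
z(x)\le CM\Big(\frac{\delta(x)-\rho}r\Big)^\beta+br^2
\qquad\text{for all }x\in D_\rho,\ r>0 .
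$$
\end{lemma}

\begin{proof}
The sets $D_\rho$ satisfy \eqref{CDC} uniformly in $\rho$. Indeed, let
$\xi\in\partial D_\rho$ and let $\xi'$ be a nearest point of $\partial\Omega$. Then
$\ol B_r(\xi)\setminus D_\rho$ contains a ball of radius $r/2$ if $r\le2\rho$, and it
contains $\ol B_{r/2}(\xi')\setminus\Omega$ if $r>2\rho$. Consequently the harmonic
measure of $\partial B_r(\xi)$ in $D_\rho\cap B_r(\xi)$ is at most $C(|x-\xi|/r)^\beta$ at
the point $x$; see \cite{Ancona} or \cite[Chapter 6]{HKM}. Choose $\xi$ nearest to $x$, so
that $|x-\xi|\le\delta(x)-\rho$. Now compare $z$ with $M$ times this harmonic measure plus
$b(r^2-|\cdot-\xi|^2)/2N$.
\end{proof}

\subsection{Keller--Osserman type bounds}
The upper bound holds in every open set. We need it in a step-by-step form.

\begin{lemma}\label{l-upper}
Let $v$ be a sub-solution in $\Omega$ and $v(x)\ge t>0$.
\begin{itemize}
\item[(i)] If $\delta(x)>\sqrt{2N}\,\ell(t)$, then $v(y)\ge2t$ for some $y$ with
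$|y-x|\le\sqrt{2N}\,\ell(t)$.
\item[(ii)] We have $\delta(x)\le\sqrt{2N}\,T(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
By continuity it suffices to prove (i) when $v(x)>t$. The function
$\big(v(y)-t-f(t)|y-x|^2/2N\big)_+$ is subharmonic and positive at $x$. Hence it is
positive somewhere on the sphere $|y-x|=\sqrt{2N}\,\ell(t)$, which proves (i). If (ii)
failed, repeated use of (i) would make $v$ unbounded on a compact subset of $\Omega$.
\end{proof}

\begin{lemma}\label{l-lower}
For $0<\eta<1$ there is $c_\eta>0$, depending only on $\eta$, $N$ and $c_0$, such that
every super-solution $u\ge0$ in $\Omega$ has the following properties for all $t>0$.
\begin{itemize}
\item[(i)] If $\liminf_{x\to\partial\Omega}u\ge t$, then $u\ge(1-\eta)t$ on
$\{\delta\le c_\eta\ell(t)\}$.
\item[(ii)] If $u\to\infty$ at $\partial\Omega$, then $u\ge(1-\eta)t$ on
$\{\delta\le c_\eta T(t)\}$.
\end{itemize}
\end{lemma}

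\begin{proof}
Suppose that $u\ge t$ on $\{\delta\le\rho\}$. For $\rho=0$ this is understood as the
hypothesis of (i). Apply Lemma \ref{l-cdc} to $z=(t-u)_+$ with $M=t$, $b=f(t)$ and
$r=\sqrt{\eta/2}\,\ell(t)$. We get
\begin{equation}\label{e-step}
u\ge(1-\eta)t\quad\text{on }\{\delta\le\rho+c_\eta\ell(t)\}.
\end{equation}
This contains (i). For (ii), use \eqref{e-step} with $\eta=1/2$ successively at the levels
$2^kt,2^{k-1}t,\dots,2t$, and let $k\to\infty$. This gives $u\ge t$ on
$\{\delta\le c_{1/2}T(2t)\}$. One more application of \eqref{e-step} proves (ii), after
$c_\eta$ is replaced by $\min\{c_\eta,c_{1/2}\}$.
\end{proof}

\subsection{Thickness of the level sets}
We use the generalized Harnack inequality of Julin \cite{Julin}. After scaling it reads as
follows. There is $C_0=C_0(N)$ such that, for every nondecreasing $f\ge0$ and every
nonnegative solution of $\Delta U=f(U)$ in a neighbourhood of $\ol B_{2r}(y)$,
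\begin{equation}\label{e-harnack}
\int_{\inf_{B_r(y)}U}^{\sup_{B_r(y)}U}\frac{ds}{r\sqrt{F(s)}+s}\le C_0 .
\end{equation}
We shall combine it with the inequality $\sqrt{F(s)}\le s/\ell(s)$.

\begin{lemma}\label{l-thick}
Let $U\ge0$ solve $\Delta U=f(U)$ in $\Omega$, and let $s:=U(x)>0$. Let $k\ge0$ be an
integer and $r\ge\sum_{i=0}^k\ell(2^is)$. Then either $\delta(x)\le Cr$, or $B_{Cr}(x)$
contains a ball of radius $r$ on which $U\ge2^ks$.
\end{lemma}

\begin{proof}
Put $\ell_i:=\ell(2^is)$. Let $j>k$ be the first index with
$\sum_{k<i\le j}\min\{\ell_i,r\}>4C_0r$, and let $j=\infty$ if there is none. At most
$4C_0$ of the numbers $\ell_i$, $k<i<j$, exceed $r$. Since $\ell_k\le r$ and
$\ell_{i+1}\le\sqrt2\,\ell_i$, none of them exceeds $4^{C_0}r$. Hence
$\sum_{i<j}\ell_i\le C_1r$ with $C_1=C_1(N)$.

Suppose that $\delta(x)>(\sqrt{2N}C_1+2)r$. By Lemma \ref{l-upper}, $j$ is finite and
$U(y)\ge2^js$ for some $y$ with $|y-x|\le\sqrt{2N}C_1r$. Moreover,
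$$
\int_{2^ks}^{2^js}\frac{d\sigma}{r\sqrt{F(\sigma)}+\sigma}
\ge\sum_{k<i\le j}\frac1{2(r/\ell_i+1)}
\ge\frac1{4r}\sum_{k<i\le j}\min\{\ell_i,r\}>C_0 .
$$
So \eqref{e-harnack} gives $U\ge2^ks$ on $B_r(y)$.
\end{proof}

\subsection{A Phragm\'en--Lindel\"of type bound}
Let $U$ solve \eqref{e-U} with $D=\Omega$. Corollary \ref{c-stab} bounds the harmonic $w$
from \eqref{e-w} by $C(t+f(t))$ on $\{U\le t\}$. For large $t$ this is far too weak. The
sets $\{U>t\}$ may contain balls much larger than $T(t)$, and the torsion functions in
Theorem \ref{t-super} ignore the part of $\partial\Omega$ which runs through them. We
therefore use $h_\alpha$ with $\alpha$ a small multiple of $T(t)^{-2}$. The next lemma
shows that the extra term $\alpha$ can be absorbed.

\begin{lemma}\label{l-absorb}
Let $t>0$, $0<\eps\le1$ and $\alpha=\eps\,T(t)^{-2}$. Then
$$
\alpha\,G_\alpha\big(h_\alpha\one_{\{U>t\}}\big)\le C\eps^{3/4}h_\alpha
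\quad\text{in }\Omega .
$$
\end{lemma}

\begin{proof}
Write $h=h_\alpha$, $t_n=2^nt$ and $\ell_n=\ell(t_n)$. For $n\ge0$ put
$$
S_n:=\{U>t,\ t_n\le h<t_{n+1}\},\qquad
d_n:=\sum_{i=0}^{n+2}\min\big\{\ell_i,\;2^{(i-n)/2}\alpha^{-1/2}\big\}.
$$
Since $h\ge U$, the sets $S_n$ cover $\{U>t\}$.

\emph{Step 1.} Let $x\in\ol{S_n}\cap\Omega$. For $s\ge U(x)$ we have
$\alpha\ell(s)^2\le2$ by \eqref{e-ell}, and therefore
$$
t_n\le h(x)\le s+\frac{f(s)}\alpha\le\frac{3s}{\alpha\ell(s)^2}.
$$
If in addition $t_i\le s<t_{i+1}$, this and \eqref{e-ell} give
$\ell(s)\le\sqrt6\,\min\{\ell_i,2^{(i-n)/2}\alpha^{-1/2}\}$. Let $k$ be the first integer
with $2^kU(x)\ge t_{n+2}$. Then $\sum_{j=0}^k\ell(2^jU(x))\le\sqrt6\,d_n$. By Lemma
\ref{l-thick},
\begin{equation}\label{e-alt}
\delta(x)\le Cd_n,\quad\text{or}\quad
U\ge t_{n+2}\text{ on a ball of radius $d_n$ contained in }B_{Cd_n}(x).
\end{equation}

\emph{Step 2.} Let $\zeta_n:=G_\alpha\one_{S_n}$ and $M:=\max\zeta_n$. We claim that
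$M\le Cd_n^2$. Assume that $M>0$ and consider
$$
z:=\big(\zeta_n-Mh/t_{n+2}\big)_+ ,
$$
extended by zero outside $\Omega$. This function is continuous, vanishes where
$U\ge t_{n+2}$, and satisfies $-\Delta z\le\one_{S_n}$ in $\Omega$. Hence $-\Delta z\le1$
in $\R^N$. Both $\zeta_n$ and $z$ attain their maxima on $\ol{S_n}\cap\Omega$, where
$h\le t_{n+1}$. It follows that $Z:=\max z\ge M/2$.

Let $x\in\ol{S_n}\cap\Omega$ be a point with $z(x)=Z$. In both cases of \eqref{e-alt},
$B_{Cd_n}(x)$ contains a ball of radius $cd_n$ on which $z\le Z/2+d_n^2$. In the first
case this follows from Lemma \ref{l-cdc}, and the ball is centred at a boundary point
nearest to $x$. The mean value inequality on $B_{Cd_n}(x)$ now gives
$Z\le(1-c)Z+Cd_n^2$. This proves the claim.

\emph{Step 3.} We have $h\ge t_n$ on $\ol{S_n}\cap\Omega$, and $(\L+\alpha)\zeta_n=0$
elsewhere in $\Omega$. By the maximum principle and Step 2, $\zeta_n\le Cd_n^2h/t_n$. Thus
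$$
G_\alpha\big(h\one_{\{U>t\}}\big)\le\sum_nt_{n+1}\zeta_n\le Ch\sum_nd_n^2 .
$$
From $\min\{a,b\}\le a^{3/4}b^{1/4}$ we get
$d_n\le\alpha^{-1/8}\sum_{i\le n+2}2^{(i-n)/8}\ell_i^{3/4}$. By Young's convolution
inequality,
$$
\alpha\sum_nd_n^2\le C\alpha^{3/4}\sum_i\ell_i^{3/2}
\le C\alpha^{3/4}T(t)^{3/2}=C\eps^{3/4}.\qedhere
$$
\end{proof}

\begin{proposition}\label{p-PL}
{\sc(Bound on level sets)}
For $0<t<\theta$ the harmonic $w=\theta\,\partial_\theta U_\theta$ satisfies
$$
w\le Cf(t)\,T(t)^2\quad\text{on }\{U\le t\}.
$$
\end{proposition}

\begin{proof}
We may assume that the compact set $\{U\le t\}\subset\Omega$ is not empty. Since $w$ is
subharmonic, its maximum $M$ over this set is attained at a point $x$ with $U(x)=t$. By
Lemma \ref{l-upper}, $\delta(x)\le CT(t)$.

Let $\alpha=\eps\,T(t)^{-2}$ and $h=h_\alpha$. The function $z=\alpha G_\alpha1$ satisfies
$0\le z\le1$ and $-\Delta z\le\alpha$. Lemma \ref{l-cdc} with $r=\eps^{-1/4}T(t)$ gives
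$z(x)\le C\eps^{\beta/4}+\eps^{1/2}$. In view of Lemma \ref{l-absorb} we can fix
$\eps=\eps(N,c_0)$ so that
\begin{equation}\label{e-half}
\alpha\,(G_\alpha1)(x)\le\tfrac12,\qquad
\alpha\,G_\alpha\big(h\one_{\{U>t\}}\big)\le\tfrac12h\quad\text{in }\Omega .
\end{equation}

Let $y\in C(\ol\Omega)$ satisfy $\L y\le0$ in $\Omega$ and $y\le\theta$ on
$\partial\Omega$. Then $(\L+\alpha)(y-\alpha G_\alpha y)\le0$. Since $h\ge U$, the maximum
principle gives
\begin{equation}\label{e-res}
y\le h+\alpha G_\alpha y .
\end{equation}
Apply this first to $y=(w-M)_+$, which vanishes on $\{U\le t\}$. The number
$B:=\sup_{\{U>t\}}y/h$ is finite, and \eqref{e-half} and \eqref{e-res} yield
$B\le1+B/2$. Hence $w\le M+2h\one_{\{U>t\}}$ in $\Omega$. Next apply \eqref{e-res} to
$y=w$ at the point $x$. We obtain $M\le h(x)+M/2+h(x)$, and so
$$
M\le4h(x)\le4\big(t+f(t)T(t)^2/\eps\big).
$$
Since $t=f(t)\ell(t)^2\le f(t)T(t)^2$, the proof is complete.
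\end{proof}

\section{The main results}\label{s-main}

Let $\tau_\Omega$ be the solution of $-\Delta\tau_\Omega=1$ in $\Omega$ which vanishes on
$\partial\Omega$. Under \eqref{CDC} it belongs to $C(\ol\Omega)$. Solutions of \eqref{N}
are understood to be continuous in $\Omega$ and to satisfy the equation in the sense of
distributions.

\begin{theorem}\label{t-main}
Let $\Omega\subset\R^N$, $N\ge2$, be a bounded open set satisfying \eqref{CDC}, and let
$f\in C(\R)$.
\begin{itemize}
\item[(i)] If $f$ is nondecreasing, then \eqref{N} has exactly one solution if \eqref{KO}
holds, and none otherwise.
\item[(ii)] If $f$ is nondecreasing on some interval $[a,\infty)$, then any two solutions
$u,v$ of \eqref{N} satisfy $|u-v|\le C\tau_\Omega$ for some constant $C$. In particular
$u-v\to0$ at $\partial\Omega$.
\end{itemize}
\end{theorem}

We deduce the theorem from the following comparison result.

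\begin{proposition}\label{p-main}
Let $f$ be admissible and constant on $(-\infty,a]$, where $a\ge f(0)\max\tau_\Omega$. Let
$v$ be a sub-solution in $\Omega$, and let $u$ be a super-solution with $u\to\infty$ at
$\partial\Omega$. Then $v\le u$.
\end{proposition}

\subsection{Proof of Proposition \ref{p-main}}
The function $a-f(0)\tau_\Omega$ is a nonnegative sub-solution which is at most $a$. Hence
$u\ge0$. For the same reason every solution of \eqref{e-U} with $D\subset\Omega$ and
$\theta\ge a$ is nonnegative. This remains true if $f$ is replaced by a smaller admissible
function. So the standing assumption of Section \ref{s-lin} holds for all solutions used
below.

Fix $x_0\in\Omega$. Constants may now depend on $f$, $\Omega$ and $x_0$, but not on the
large levels $t$ and $\theta$. We distinguish three cases according to the behaviour of
$T(t)/T(2t)$.

\subsubsection{Fast growth: $\limsup_{t\to\infty}T(t)/T(2t)=\infty$}
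Let $\eta=2^{1/k}-1$ with an integer $k\ge2$. The quotient $T(t)/T(2t)$ is a product of
$k$ quotients of the form $T(s)/T((1+\eta)s)$. Hence there are arbitrarily large $t$ with
$$
\rho:=\sqrt{2N}\,T\big((1+\eta)t\big)\le c_\eta T(t).
$$
By Lemmas \ref{l-upper} and \ref{l-lower}, $v\le(1+\eta)t$ and $u\ge(1-\eta)t$ on
$\partial D_\rho$. Take $t$ so large that $\rho<\delta(x_0)/2$, and let $U_\theta$ solve
\eqref{e-U} in $D=D_\rho$. Then $v\le U_{(1+\eta)t}$ and $U_{(1-\eta)t}\le u$ in
$D_\rho$. By Lemma \ref{l-upper}\,(ii), $U_\theta(x_0)$ is bounded independently of
$\theta$ and $\rho$. Corollary \ref{c-stab} therefore gives
$$
v(x_0)-u(x_0)\le C\log\frac{1+\eta}{1-\eta},
$$
with $C$ independent of $\eta$. Letting $k\to\infty$ we get $v(x_0)\le u(x_0)$.

\subsubsection{Slow growth: $T(t)/T(2t)\to1$}
In this case $\ell(t)=o(T(t))$. By \eqref{e-ell}, $\psi$ and $T$ are comparable at
infinity. Moreover $\psi(t)-\psi(2t)\le C\ell(t/2)$ and $\sqrt{2F}\le\sqrt2\,\ell f$.
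Hence, as $t\to\infty$,
\begin{equation}\label{e-slow}
\frac{\psi(2t)}{\psi(t)}\to1,\qquad
\sup_{s\ge t}\frac{\sqrt{2F(s)}}{f(s)}=o(\psi(t)).
\end{equation}
Fix $\nu>1$ with $\lambda:=\nu^8\le2$. Let $U_{\theta,\lambda}$ solve \eqref{e-U} in
$\Omega$ with $f/\lambda$ in place of $f$, and let
$u^*:=\lim_{\theta\to\infty}U_{\theta,\lambda}$. By Lemma \ref{l-upper}, $u^*$ is finite.
It is a large solution for $f/\lambda$, and hence a super-solution for $f$. Since
$U_{\theta,1}\le u$, Corollary \ref{c-stab} gives
\begin{equation}\label{e-ustar}
u^*(x_0)\le u(x_0)+C\log\lambda ,
\end{equation}
with $C$ independent of $\lambda$. We claim that for all large $t$
\begin{equation}\label{e-sep}
v\le t\le u^*\quad\text{on }\{\delta=\nu^2\psi(t)\}.
\end{equation}
This implies $v\le u^*$ in $\Omega$, and letting $\nu\to1$ in \eqref{e-ustar} finishes the
case.

Let $\delta(x)=\nu^2\psi(t)$. Put $b:=(\nu^2-\nu)\psi(t)$ and
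$$
V(y):=\phi\Big(\nu^{-1}\big(\nu^2\psi(t)-\sqrt{|y-x|^2+b^2}\,\big)\Big).
$$
Then $V\ge V(x)=t$, and $V$ blows up on the boundary of a ball compactly contained in
$\Omega$. By \eqref{e-slow}, for large $t$,
$$
\Delta V\le\nu^{-2}f(V)+\frac Nb\sqrt{2F(V)}\le f(V).
$$
Hence $v(x)\le t$.

For the other inequality let $\gamma:=(1-\nu^{-1})/2$, and define $s>t$ by
$\psi(s)=\gamma\psi(t)$. By Lemma \ref{l-lower}\,(ii), $u^*\ge s$ on $\{\delta\le\rho\}$,
where $\rho:=c\gamma\psi(t)$ for some fixed $c\in(0,1)$. Let $\xi\in\partial\Omega$ be
nearest to $x$, and put
$$
W(y):=\phi\big(\psi(s)+\nu^{-3}(|y-\xi|-\rho)\big)-t .
$$
In the annulus where $|y-\xi|>\rho$ and $W>0$, we have by \eqref{e-slow}, for large $t$,
$$
\Delta W\ge\nu^{-6}f(W+t)-\frac{N-1}\rho\sqrt{2F(W+t)}\ge\nu^{-8}f(W).
$$
Intersect this annulus with $\Omega$. On the inner sphere $W<s\le u^*$, on the outer
sphere $W=0\le u^*$, and on $\partial\Omega$ the function $u^*$ blows up. So $W\le u^*$.
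At $y=x$ the argument of $\phi$ is at most $(\gamma+\nu^{-1})\psi(t)=(1-\gamma)\psi(t)$,
and this is at most $\psi(2t)$ for large $t$. Thus $u^*(x)\ge W(x)\ge t$, which proves
\eqref{e-sep}.

\subsubsection{Intermediate growth}
If neither of the preceding cases occurs, there are $K>1$ and $c_1>0$ such that
\begin{equation}\label{e-mid}
T(t)\le K\,T(2t)\quad\text{for all large }t,
\end{equation}
and such that there are arbitrarily large $t$ with $\ell(t)\ge c_1T(t)$. We call these
levels \emph{good}. Below, only levels in the range of validity of \eqref{e-mid} are used.

\emph{Step 1: a short path of solutions joining $u$ to $v$.} Let $t\ge2a$ be a good level
and let $\Lambda\ge2$ be a power of $2$, to be fixed independently of $t$. Choose a smooth
nondecreasing function $\chi$ with
$$
\chi(s)=s\ \text{ for }s\le t/2,\qquad
\frac s{2\Lambda}\le\chi(s)\le s\ \text{ for }s\ge0,\qquad\chi(\Lambda t)\le t .
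$$
The function $\tilde f:=f\circ\chi\le f$ is admissible. Denote its associated quantities
by a tilde. From $\tilde f(s)\ge f(s/2\Lambda)$ and \eqref{e-mid} we get
\begin{equation}\label{e-tilde}
\tilde\psi(0)\le\sqrt{2\Lambda}\,\psi(0),\qquad
\tilde T(s)\le\sqrt{2\Lambda}\,T(s/2\Lambda)\le CT(s)\quad\text{for large }s,
\end{equation}
uniformly in $t$. For $t/2\le\theta\le\Lambda t$ let $U_\theta$ solve \eqref{e-U} in
$\Omega$ with $\tilde f$ in place of $f$.

The function $U_{t/2}$ solves the original equation, so $U_{t/2}\le u$. The function
$U_{\Lambda t}$ is a super-solution of the original equation. By Lemma
\ref{l-lower}\,(i) for $\tilde f$, it is at least $\Lambda t/2\ge t$ on
$\{\delta\le c_{1/2}\tilde\ell(\Lambda t)\}$. Moreover
$\tilde\ell(\Lambda t)\ge\sqrt\Lambda\,\ell(t)\ge\sqrt\Lambda\,c_1T(t)$. Fix $\Lambda$ so
that $c_{1/2}c_1\sqrt\Lambda\ge\sqrt{2N}$. By Lemma \ref{l-upper},
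$v\le t\le U_{\Lambda t}$ on $\{\delta=\sqrt{2N}\,T(t)\}$. For large $t$ it follows that
\begin{equation}\label{e-path}
v(x_0)-u(x_0)\le U_{\Lambda t}(x_0)-U_{t/2}(x_0)
=\int_{t/2}^{\Lambda t}w_\theta(x_0)\,\frac{d\theta}\theta ,
\end{equation}
where $w_\theta=\theta\,\partial_\theta U_\theta$.

Fix $\theta$, and write $U=U_\theta$ and $w=w_\theta$. The operators $\L$ and $G$ are
formed with $\tilde f$. By Lemma \ref{l-upper}, Corollary \ref{c-stab} and
\eqref{e-tilde}, there are constants $s_0$ and $C$, independent of $t$ and $\theta$, such
that
\begin{equation}\label{e-total}
U(x_0)<s_0,\qquad G\big(\tilde f(U)\big)(x_0)\le C .
\end{equation}

\emph{Step 2: the contribution of one good level.} Fix an integer $n\ge2$ with
$n\log2>2C_0$. Let $\sigma<t/2$ be a large good level with $4^{-n}\sigma>s_0$. Put
$$
I:=[4^{-n}\sigma,\sigma],\qquad\Psi_I:=G\big(f(U)\one_{\{U\in I\}}\big).
$$
Note that $\tilde f=f$ on $[0,\sigma]$. We claim that
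\begin{equation}\label{e-one}
w(x_0)\le C\,\Psi_I(x_0),
\end{equation}
with $C$ independent of $\sigma$, $t$ and $\theta$.

Proposition \ref{p-PL}, \eqref{e-tilde} and the goodness of $\sigma$ give
\begin{equation}\label{e-wgood}
w\le Cf(\sigma)T(\sigma)^2\le Cf(\sigma)\ell(\sigma)^2=C\sigma
\quad\text{on }\{U\le\sigma\}.
\end{equation}
Let $y$ be a point with $U(y)=2^{-n}\sigma$. By Lemma \ref{l-lower}\,(i),
$\delta(y)>c_{1/2}\ell(\sigma)$. Put $r:=\min\{c_{1/2}/2,\,2^{-n}\}\,\ell(\sigma)$. For
$s\in I$ we have $\ell(s)\ge2^{-n}\ell(\sigma)\ge r$ by \eqref{e-ell}, and hence
$r\sqrt{F(s)}+s\le2s$. If $U$ took a value outside $I$ on $B_r(y)$, the integral in
\eqref{e-harnack} would be at least $\frac n2\log2>C_0$. So $U\in I$ on $B_r(y)$. On this
ball, by \eqref{e-mid},
$$
f(U)\ge f(4^{-n}\sigma)\ge\frac{4^{-n}\sigma}{T(4^{-n}\sigma)^2}
\ge\frac{c\,\sigma}{T(\sigma)^2}\ge\frac{c\,\sigma}{r^2}.
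$$
Since $\L|x-y|^2\ge-2N$, the function
$$
C\sigma\,\frac{|x-y|^2}{r^2}+C'\Psi_I(x)
$$
is a super-harmonic in $B_r(y)$ if $C'$ is a large enough constant. By \eqref{e-wgood} it
dominates $w$ on $\partial B_r(y)$. Hence $w(y)\le C'\Psi_I(y)$.

This holds at every point of $\{U=2^{-n}\sigma\}$. As $\Psi_I$ is a super-harmonic, it
holds throughout $\{U<2^{-n}\sigma\}$, and \eqref{e-one} follows.

\emph{Step 3: summation.} Given an integer $J$, choose $J$ good levels as in Step 2 whose
intervals $I$ are disjoint. Then choose the good level $t$ larger than twice the largest
of them. Adding the inequalities \eqref{e-one} and using \eqref{e-total}, we obtain
$w_\theta(x_0)\le C/J$ for all $\theta\in[t/2,\Lambda t]$. By \eqref{e-path},
$$
v(x_0)-u(x_0)\le\frac{C\log(2\Lambda)}J .
$$
Since $J$ is arbitrary, Proposition \ref{p-main} is proved.\qed

\subsection{Proof of Theorem \ref{t-main}}
We start with (ii). Let $u$ and $v$ be large solutions, and let $m_0$ be a common lower
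bound. The function $f$ tends to $+\infty$. Otherwise $u+C\tau_\Omega$ would be
superharmonic for some $C$ and would blow up at $\partial\Omega$, which contradicts the
minimum principle.

Choose large numbers $s_k\uparrow\infty$ with $f(s_1)>0$ and $f(s_{k+1})-f(s_k)\le1$. Let
$\hat f$ be a smooth nondecreasing function which agrees with $f$ at the points $s_k$ and
is constant on $(-\infty,s_1]$. Then $|f-\hat f|\le C$ on $[m_0,\infty)$ for some $C$.
Since $\hat f$ is nondecreasing,
\begin{equation}\label{e-red}
u+C\tau_\Omega\ \text{ is a super-solution and }\ v-C\tau_\Omega\
\text{ is a sub-solution for }\hat f .
\end{equation}

The function $\hat f$ satisfies \eqref{KO}. Otherwise the solution of $y''=\hat f(y)$,
$y(0)=k$, $y'(0)=0$ would exist on all of $\R$, and comparison would give
$u+C\tau_\Omega\ge y(x_1)\ge k$ for every $k$. It follows that $f$ satisfies \eqref{KO}
as well.

Adding a constant to the unknown function translates $\hat f$. So we may assume that
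$\hat f$ satisfies the hypothesis of Proposition \ref{p-main}. That proposition and
\eqref{e-red} give $v-u\le2C\tau_\Omega$. Exchanging $u$ and $v$ proves (ii).

Now let $f$ be nondecreasing. By (ii), the difference of two large solutions tends to zero
at $\partial\Omega$, so it vanishes by the comparison principle. We have also seen that
\eqref{KO} is necessary for existence. If \eqref{KO} holds, the solutions with constant
boundary value $\theta$ increase with $\theta$. They are locally bounded by \eqref{e-red}
and Lemma \ref{l-upper}. Their limit is a large solution.\qed

\begin{remark}
Neither monotonicity nor thickness can simply be dropped. For $f(u)=u^2(1+\cos u)$ there
are infinitely many large solutions in a ball \cite{DDGR}. For $f(u)=u_+^p$ with $p>1$ and
$(N-2)p<N$ there are infinitely many in a punctured ball, since the strength of the
singularity at the puncture can be prescribed; see \cite{Veron,CDG}.
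\end{remark}

\section{Planar domains and dependence on the domain}\label{s-cons}

In this section $f$ is continuous and nondecreasing and satisfies \eqref{KO}. Define the
Hardy constant by
$$
C_H(\Omega):=\inf\Big\{\int_\Omega|\nabla\varphi|^2\,dx\Big/
\int_\Omega\frac{\varphi^2}{\delta^2}\,dx:\ 0\not\equiv\varphi\in C_c^\infty(\Omega)\Big\}.
$$
For a bounded planar domain, $C_H(\Omega)>0$ is equivalent to \eqref{CDC}, and both hold
if $\Omega$ is simply connected \cite{Ancona}. Theorem \ref{t-main} therefore has the
following consequence.

\begin{corollary}
Problem \eqref{N} has exactly one solution in every bounded domain $\Omega\subset\R^2$
with $C_H(\Omega)>0$. In particular this is true in every bounded simply connected planar
domain.
\end{corollary}

Uniqueness also gives continuous dependence on the domain. For example, the large
solutions in the polygons which approximate the von Koch snowflake converge to the large
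solution in the snowflake.

\begin{corollary}
Let the open sets $\Omega^n$ and $\Omega$ lie in a fixed ball and satisfy \eqref{CDC} with
the same constant. Assume that
$\dist(\cdot,\R^N\setminus\Omega^n)\to\dist(\cdot,\R^N\setminus\Omega)$ uniformly. Then
the large solutions $u_n$ in $\Omega^n$ converge locally uniformly in $\Omega$ to the
large solution in $\Omega$.
\end{corollary}

\begin{proof}
All $u_n$ lie above the large solution in a bigger ball. Hence \eqref{e-red} holds with
$\hat f$ and $C$ independent of $n$. Lemmas \ref{l-upper} and \ref{l-lower} then bound
$u_n$ from above and from below in terms of $\dist(x,\partial\Omega^n)$ alone. The lower
bound tends to $+\infty$ as this distance tends to zero. By interior estimates every
subsequence has a further subsequence which converges locally uniformly to a large
solution in $\Omega$. This solution is unique by Theorem \ref{t-main}.
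\end{proof}

\section{Open problems}\label{s-open}

\begin{problem}
Theorem \ref{t-main} does not cover the equation $-\Delta u-\mu\delta^{-2}u+f(u)=0$ with
$\mu\ne0$. Is its large solution unique for every nondecreasing $f$ if \eqref{CDC} holds
and $0<\mu<C_H(\Omega)$? The proof of Lemma \ref{l-torsion} uses that the coefficients are
constant.
\end{problem}

\begin{problem}
For which bounded open sets does \eqref{N} have exactly one solution for every
nondecreasing $f$ satisfying \eqref{KO}? Is there a criterion of Wiener type?
\end{problem}

\begin{problem}
Does Theorem \ref{t-main} remain true for $\Delta u=b(x)f(u)$, where $b$ is measurable and
lies between two positive constants?
\end{problem}

\end{document}
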